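\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\QS}{\operatorname{QS}}
\newcommand{\Co}{\operatorname{H}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\bx}{\bar{x}}
\newcommand{\nat}{\natural}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\id}{\mathrm{id}}
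\newcommand{\vtheta}{\vec{\theta}}

\begin{document}

\title[Pseudo-Rotations of Products of Spheres]
{Hamiltonian Pseudo-Rotations of Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamiltonian diffeomorphisms with finitely many periodic points
on a product of two-spheres of arbitrary areas. Without any
non-degeneracy or non-resonance hypothesis, we prove that the iterates
of such a map return arbitrarily close to the identity in the spectral
norm, at a rate controlled by the Floquet multipliers. Consequently, the
theorems of Ginzburg and G\"urel on invariant sets, Lagrangian
Poincar\'e recurrence and $C^0$-rigidity for pseudo-rotations of $\CP^n$
have counterparts on $(S^2)^n$. We also show that, for commensurable
areas, every Hamiltonian diffeomorphism of $(S^2)^n$ has at least $n+1$
periodic points. For $\CP^n$, the proofs depend on the large minimal
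Chern number. Here that number is two, and its role is taken over by a
vanishing property of the quantum Steenrod square.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with Hamiltonian diffeomorphisms with finitely
many periodic points on
$$
M=S^2\times\cdots\times S^2\quad(n\text{ factors}),\qquad
\omega=\omega_1\oplus\cdots\oplus\omega_n ,
$$
where the areas $a_1,\ldots,a_n$ of the factors are arbitrary. We set
$a=a_1+\cdots+a_n$.

We prove that every such map is recurrent in the spectral norm $\gamma$.
From this we obtain invariant sets near its periodic points, recurrence
of Lagrangian submanifolds and, under a Liouville condition,
$C^0$-rigidity. What is new is that these conclusions hold for all such
maps on manifolds whose minimal Chern number stays bounded as the
dimension grows. We first explain why this is an issue.

\subsection{Pseudo-rotations and spectral recurrence}
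Loosely speaking, a pseudo-rotation is a Hamiltonian diffeomorphism with
as few periodic points as Floer theory allows. Generic elements of a
toric action are examples. So are the ergodic maps produced by the
conjugation method of Anosov and Katok \cite{AK}, which Le Roux and
Seyfaddini \cite{LRS} carried out on all toric manifolds.

Ginzburg and G\"urel \cite{GG18} discovered that a pseudo-rotation
$\varphi$ of $\CP^n$ satisfies $\gamma(\varphi^{k_i})\to0$ for some
$k_i\to\infty$, and they found that Floer theory controls much of its
dynamics. Their argument runs as follows. The mean index of an orbit
carrying a given homology class is confined to an interval of length
$2n$. For suitable iterates all mean indices are close to $2N\Z$, where
$N$ is the minimal Chern number. When $N=n+1$, the two facts together
pin the mean index down. When $N$ is small compared with $n$, they leave
many possibilities.

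Later work has reached more general manifolds in other respects.
Shelukhin \cite{Sh22} proved a homological form of the Hofer--Zehnder
conjecture for monotone manifolds with semisimple quantum homology, and
Bai and Xu \cite{BX} proved it for toric manifolds. These theorems count
periodic points, but do not give recurrence in the $\gamma$-norm.
Pseudo-rotations are also known to force the existence of holomorphic
spheres; see \cite{BSWX,CGG20,CGG22,Sh20}. Finally, Joksimovi\'c and
Seyfaddini \cite{JS} proved recurrence, even in the Hofer norm, for
those pseudo-rotations which are limits of conjugates of elements of a
torus action. To our knowledge, spectral recurrence of arbitrary
pseudo-rotations of $(S^2)^n$ was open for general $n$, even for
non-degenerate maps and equal areas.

\subsection{Main results}
Let $\varphi$ be a Hamiltonian diffeomorphism of $M$ with finitely many
periodic points. Choose $k_0\in\N$ so that $\varphi^{k_0}$ fixes all of
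them, and so that every eigenvalue of $D\varphi^{k_0}$ at these points
whose argument is a rational multiple of $\pi$ is real and positive. Let
$e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_m}$ be all the eigenvalues on
the unit circle, and put
$$
\vtheta=(\theta_1,\ldots,\theta_m)\in\T^m,\qquad
\|\vtheta\|=\max_j\operatorname{dist}(\theta_j,\Z).
$$
The spectral norm below is taken with coefficients in $\F_2$.

\begin{Theorem}\label{thm:gamma}
Let $\varphi$ be a Hamiltonian diffeomorphism of $M$ with finitely many
periodic points. Then
$$
\gamma\big(\varphi^{2k_0k}\big)\leq 8na\,\|k\vtheta\|
\quad\text{for all }k\in\N .
$$
In particular, for every $\epsilon>0$ the set of $\ell\in\N$ with
$\gamma(\varphi^\ell)<\epsilon$ has positive lower density.
\end{Theorem}

The theorem is proved in Section \ref{sec:gamma}. The next three results
correspond to the three main theorems of \cite{GG18}. We write $\HF(x)$
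for the local Floer homology of $x$ over $\F_2$.

\begin{Theorem}\label{thm:sets}
Let $\varphi$ be as in Theorem \ref{thm:gamma}, and let $x$ be a
periodic orbit with $\HF(x^k)\neq0$ for all $k\in\N$. Then $x$ is not
isolated as an invariant set. In particular, a Hamiltonian
diffeomorphism of $M$ with a hyperbolic periodic orbit has infinitely
many periodic points.
\end{Theorem}

The analogous theorems in \cite{GG14,GG18} require $N$ to grow linearly
with $n$.

\begin{Theorem}\label{thm:LPR}
Let $\varphi$ be as in Theorem \ref{thm:gamma}, and let $L\subset M$ be
a closed Lagrangian submanifold. Then
$\varphi^\ell(L)\cap L\neq\emptyset$ for a set of $\ell\in\N$ of
positive lower density.
\end{Theorem}

For general Hamiltonian diffeomorphisms, Lagrangian Poincar\'e
recurrence fails, as shown by Bro\'ci\'c and Shelukhin \cite{BS} and by
Schmitz \cite{Sc}.

\begin{Theorem}\label{thm:C0}
Let $\varphi$ be as in Theorem \ref{thm:gamma}. Suppose that $\vtheta$
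is exponentially Liouville: for every $c>0$ there are infinitely many
$k$ with $\|k\vtheta\|<e^{-ck}$. Then $\varphi^{k_i}\to\id$ uniformly
for some $k_i\to\infty$.
\end{Theorem}

Some arithmetic condition is necessary here, since Wang, Yu and Zhou
\cite{WYZ} have constructed mixing pseudo-rotations of $S^2$.

Our last result concerns all Hamiltonian diffeomorphisms. Jiao \cite{Ji}
recently found one on $S^2\times S^2$ with only two fixed points, fewer
than the cup-length bound in Arnold's conjecture. The bound does hold
for periodic points.

\begin{Theorem}\label{thm:Arnold}
Suppose that $a_1,\ldots,a_n$ are commensurable. Then every Hamiltonian
diffeomorphism of $M$ has at least $n+1$ periodic points.
\end{Theorem}

Let us describe the proof of Theorem \ref{thm:gamma}. Modulo two, the
square of every class in the quantum cohomology of $M$ is a multiple of
the unit. Moreover, this multiple receives no equivariant correction
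when the square is replaced by the quantum Steenrod square. Combining
this with Seidel's equivariant pair-of-pants product \cite{Se}, we show
that \emph{every} iterate of $\varphi$ has a fixed point carrying a
local Floer class with non-zero square (Proposition \ref{prop:square}).
Such a point is a local maximum of a generating function. When
$\|k\vtheta\|$ is small, the class can then be squared many times, and
the $\gamma$-norm doubles at each step. The $\gamma$-norm is bounded, so
it must have been small at the start.

Several ingredients are borrowed. Comparing the quantum Steenrod square
with the action filtration is the method of Shelukhin \cite{Sh20} and of
\c Cineli, Ginzburg and G\"urel \cite{CGG22}, who use it to find
holomorphic spheres. Long products of zero energy appear in
\cite{CGG20}. Proposition \ref{prop:d=0} is Shelukhin's argument from
\cite{Sh22}, applied after a generic twist of the coefficients in the
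spirit of \cite{BX}. The main new step is Proposition \ref{prop:square}.

These results fall short of the general problem, which is to prove
spectral recurrence of pseudo-rotations on every closed symplectic
manifold. We do not settle it for arbitrary toric or flag manifolds; see
Remark \ref{rmk:limit}.

\section{Preliminaries}

In this section we fix conventions and collect the standard facts used
below.

\subsection{Conventions and notation}\label{sec:conv}
Our signs are those of \cite{GG18}. Attaching a sphere $A$ to a capped
orbit $\bx$ lowers the action $\CA_H(\bx)$ by $\omega(A)$. It lowers the
Conley--Zehnder index $\mu$ and the mean index $\hmu$ by $2c_1(A)$. A
non-degenerate maximum of a $C^2$-small function has $\mu=n$. We grade
Floer complexes by
$$
\deg=n-\mu,
$$
so that the differential has degree one and the pair-of-pants product
adds degrees. We denote concatenation by $H\nat K$, the $k$th iterate by
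$H^{\nat k}$, and a Hamiltonian generating the inverse isotopy by
$H^\inv$.

Let $J_0$ be the product complex structure. All almost complex
structures on $M$ are $\omega$-compatible and lie in a small
$C^\infty$-compact set containing $J_0$. A small ball in one of Floer's
spaces of perturbations will do, and it suffices for transversality.
These structures are also tamed by the monotone form
$\bigoplus\omega_i/a_i$. Hence every non-constant holomorphic sphere has
$c_1\geq2$.

Several papers cited below assume that the manifold is (weakly) monotone
and use a single Novikov variable. In the constructions that we quote,
the assumption serves to control sphere bubbling, which the inequality
$c_1\geq2$ does for us. Their identities come from one-dimensional
moduli spaces and hold for each homology class of curves separately.
Thus they apply with the following coefficients.

Let $\kk=\F_2(t_1,\ldots,t_n)$. Let $\Lambda$ be the field of series
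$\sum c_jT^{s_j}$ with $c_j\in\kk$ and real exponents $s_j\to\infty$. We
give it the absolute value $e^{-s}$, where $s$ is the least exponent
that occurs. Put $q_i=t_iT^{a_i}$, and put $q^A=\prod q_i^{A_i}$ for
$A\in\Co_2(M;\Z)=\Z^n$.

The Floer complex of a non-degenerate $H$ is spanned over $\Lambda$ by
the capped orbits, with $\bx\#A=q^A\bx$. It has the non-archimedean norm
$$
\Big\|\sum_x b_x\bx\Big\|=\max_x|b_x|\,e^{\CA_H(\bx)}.
$$
Multiplying the generators by powers of $T$ gives an orthonormal basis.
The \emph{reduction} of a vector or a linear map of norm at most one is
obtained by writing it in orthonormal bases and discarding all positive
powers of $T$.

\subsection{Quantum cohomology and spectral invariants}
Let $u_i\in\Co^2(M;\F_2)$ be the generator pulled back from the $i$th
factor. The quantum cohomology is
$$
\QH=\Lambda[u_1,\ldots,u_n]/(u_i^2-q_i).
$$
It has the basis $u_I=\prod_{i\in I}u_i$, where
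$I\subset\{1,\ldots,n\}$. For $b=\sum b_Iu_I$ we write
$\varepsilon(b)=b_\emptyset$. Since the characteristic is two,
\begin{equation}\label{eq:scalar}
b*b=\varepsilon(b*b)\cdot1\quad\text{for every }b\in\QH .
\end{equation}

We identify Floer homology with $\QH$ by the PSS isomorphism. Let
$\|b\|_H$ be the least norm of a cycle representing $b$. Its logarithm
is the spectral invariant of $b$, and it extends to all $H$ by
continuity. We have $\|b\|_0=\max|b_I|$ and
\begin{equation}\label{eq:triangle}
\|b*b'\|_{H\nat K}\leq\|b\|_H\|b'\|_K .
\end{equation}
The norms $\|\cdot\|_H$ and $\|\cdot\|_{H^\inv}$ are dual under the
Poincar\'e pairing; see \cite{EP,Us}. Set
$$
\gamma(H)=\log\big(\|1\|_H\,\|1\|_{H^\inv}\big).
$$
The usual mod $2$ spectral norm $\gamma(\varphi)$ is defined in the same
way with all $t_i=1$, followed by an infimum over the Hamiltonians
generating $\varphi$.

The variables $t_i$ are introduced for the sake of the next lemma, whose
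proof is the argument of Entov and Polterovich \cite{EP}.

\begin{Lemma}\label{lem:bounded}
For every $H$ we have $\gamma(H)\leq a$.
\end{Lemma}

\begin{proof}
The elements $v_i=T^{-a_i/2}u_i$ satisfy $v_i^2=t_i$. Let $|\cdot|'$ be
the norm for which the monomials $v_I$ are orthonormal. The reduction of
its unit ball is the field $\kk(\sqrt{t_1},\ldots,\sqrt{t_n})$. Hence
$|\cdot|'$ is multiplicative, and $\QH$ is a field. Moreover,
$\|b\|_0\leq e^{a/2}|b|'$. By \eqref{eq:triangle}, for $b\neq0$,
$$
\Big|\int_Mb\Big|\cdot\|1\|_H\leq\|b\|_0\,\|b^{-1}\|_0\,\|b\|_H
\leq e^a\|b\|_H .
$$
By duality, $\|1\|_{H^\inv}=\sup_b|\int_Mb|/\|b\|_H$, and the lemma
follows.
\end{proof}

Consider a finite-dimensional complex with an orthonormal basis and a
differential $d$ of norm at most one. It is an orthogonal sum of
one-dimensional complexes and of two-dimensional complexes
$dy=T^{\beta}z$, where $y,z$ are orthonormal and $\beta\geq0$; see
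\cite{UZ}. The numbers $\beta$ are the lengths of the finite bars, and
we denote their sum by $\beta(d)$. If $r$ is the rank of $d$, then
\begin{equation}\label{eq:minors}
e^{-\beta(d)}=\max\{|D|: D\text{ is an }r\times r\text{ minor of }d\}.
\end{equation}
Kislev and Shelukhin \cite{KS} proved that each finite bar of the Floer
complex of $H$ has length at most $\gamma(H)$. For us, therefore, all
finite bars have length at most $a$.

\subsection{Local Floer homology and the reduced complex}
\label{sec:local}
Let $x$ be an isolated fixed point. We use three properties of its local
Floer homology $\HF(x)$; see \cite{Ci,GG10,SZ}.
\begin{itemize}
\item[(L1)] For a non-zero homogeneous class $\alpha\in\HF(\bx)$, the
\emph{defect}
$$
\df\alpha=\deg\alpha+\hmu(\bx)
$$
lies in $[0,2n]$. It does not depend on the capping, or on the isotopy
used to generate the germ of the map.
\item[(L2)] If all iterates $x^k$ are isolated, then $\dim\HF(x^k)$ is
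bounded in $k$.
\item[(L3)] Suppose that $x$ is an isolated fixed point of two germs and
of their composition. Then pairs of pants of small energy define a
product on the local homology groups. The groups and the product are
invariant under deformations in which $x$ remains uniformly isolated for
all three maps.
\end{itemize}
In particular, there is a product $\HF(x)\otimes\HF(x)\to\HF(x^2)$, and
it adds defects.

Suppose that $\varphi_H$ has finitely many fixed points. Following
\cite{Sh22}, we can compute its Floer homology by a \emph{reduced
complex}
$$
C(H)=\bigoplus_x\HF(x)\otimes\Lambda .
$$
Here is the construction. Take a small non-degenerate perturbation of
$H$, and assign to each of its capped orbits the action of the nearby
capped orbit of $H$. By Gromov compactness, a Floer cylinder either
stays near one orbit of $H$ or has energy bounded below independently of
the perturbation. In the first case it preserves the assigned action,
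and in the second it lowers it. The cylinders of the first kind form the
local differentials, which we remove by the homological perturbation
lemma.

The differential of $C(H)$ has norm less than one. Up to isometry,
$C(H)$ is independent of the perturbation, and it induces the norm
$\|\cdot\|_H$ on $\QH$. We always use an orthonormal basis obtained by
rescaling homogeneous bases of the groups $\HF(x)$. The same discussion
applies to pairs of pants and to cap products. These operations do not
increase the norm, and their reductions are the corresponding local
operations.

\section{Background results on the equivariant product}

Let $h$ be a variable of degree one. Let $\CR$ be the ring of series
$\sum c_jT^{s_j}$ with $c_j\in\kk[h]$ and $s_j\to\infty$. Let
$\CK\supset\CR$ be the field of such series with $c_j\in\kk(h)$. The
absolute value is defined as for $\Lambda$, so $|h|=1$. Setting $h=0$
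gives a homomorphism $\CR\to\Lambda$, and
\begin{equation}\label{eq:specialize}
\big|f|_{h=0}\big|\leq|f|\quad\text{for all }f\in\CR .
\end{equation}

We recall the quantum Steenrod square from \cite{Wi1}. For a class
$b\in\Co^d(M;\F_2)$ dual to a cycle $Z$, it has the form
$$
\QS(b)=\sum_{A,\,j\geq0}\QS_{A,j}(b)\,q^Ah^j,\qquad
\QS_{A,j}(b)\in\Co^{2d-2c_1(A)-j}(M;\F_2).
$$
Choose a generic family of small perturbations $Z_w$ of $Z$, with
$w\in S^\infty$. The value of $\QS_{A,j}(b)$ on a cycle $Y$ counts pairs
$(w,v)$. Here $w$ lies in a $j$-dimensional hemisphere, and $v$ is a
holomorphic sphere of class $A$ with $v(0)\in Y$ and
$v(\pm1)\in Z_{\pm w}$. The map $\QS$ extends additively to $\QH$ with
$\QS(\lambda b)=\lambda^2\QS(b)$. At $h=0$ it is the quantum square.

The following statement combines Seidel's theorem \cite{Se}, its closed
and local versions \cite{CGG22,Sh22,SZ}, and Wilkins's comparison
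theorem \cite{Wi2}. We denote by $\tau$ the interchange of the factors
of a tensor square.

\begin{Theorem}[\cite{CGG22,Se,Sh22,SZ,Wi2}]\label{thm:equivariant}
Suppose that $\varphi_H^2$ has finitely many fixed points. There are a
differential $d_{eq}$ on $C(H^{\nat2})\otimes\CR$ and an $\CR$-linear
chain map
$$
\wp\colon\big(C(H)\otimes C(H)\otimes\CR,\ d+h(1+\tau)\big)
\longrightarrow\big(C(H^{\nat2})\otimes\CR,\ d_{eq}\big),
$$
both of norm at most one. At $h=0$ they are the Floer differential and
the pair-of-pants product. Furthermore:
\begin{itemize}
\item[(i)] The reduction of $\wp$ is a sum of degree-preserving maps
$$
\HF(\bx)\otimes\HF(\bx)[h]\to\HF(\bx^2)[h].
$$
It is a quasi-isomorphism over $\kk(h)$.
\item[(ii)] There is an isomorphism of $\CR$-modules $\Psi$ from the
homology of $d_{eq}$ to $\QH\otimes\CR$, lifting the PSS identification,
such that $\Psi[\wp(z\otimes z)]=\QS([z])$ for every cycle $z$.
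\end{itemize}
\end{Theorem}

\begin{Remark}
The maps are defined over $\CR$ for any choice of the areas. Indeed, the
almost complex structures vary in a compact set, so only finitely many
classes of curves occur below a given energy. The class of a curve
determines the power of $h$ by the index formula.

For non-degenerate orbits, (i) is Seidel's formula
$\bx\otimes\bx\mapsto h^{2\deg\bx-\deg\bx^2}\bx^2$ for the part of zero
energy. For isolated orbits, it follows by filtering the local complexes
by the action of the perturbation.
\end{Remark}

The next lemma is the special feature of $M$ on which the paper depends.

\begin{Lemma}\label{lem:QS}
For every $b\in\QH$ we have $\varepsilon(\QS(b))=\varepsilon(b*b)$. That
is, the coefficient of the unit in $\QS(b)$ does not involve $h$.
\end{Lemma}

\begin{proof}
It suffices to take $b=u_I$. This class has degree $2|I|$ and is dual to
$Z=\{y\in M: y_i=p_i\text{ for }i\in I\}$, where the $p_i\in S^2$ are
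fixed. The coefficient of the unit is computed with $Y$ a point $z$, and
we choose $z_i\neq p_i$ for all $i$. A term $q^Ah^j$ can occur only when
\begin{equation}\label{eq:degree}
2c_1(A)+j=4|I|.
\end{equation}

Suppose that it does occur. Let the perturbations of $Z$ and of $J_0$
tend to zero. We obtain a $J_0$-holomorphic stable map of class $A$
which passes through $z$ and meets $Z$. Its projection to each factor
has non-negative degree. For $i\in I$, the projection contains both
$z_i$ and $p_i$, so it has positive degree. Hence $c_1(A)\geq2|I|$, and
\eqref{eq:degree} gives $j=0$.
\end{proof}

\section{Squares in local Floer homology}

In this section we show that local classes with non-zero square exist,
and then we determine what they look like. In Sections \ref{sec:d=0} and
\ref{sec:square} we assume that $\varphi_H$ has finitely many periodic
points. The conclusions then apply equally to $H^{\nat k}$ and
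$(H^{\nat k})^\inv$ for every $k$.

\subsection{Vanishing of the differential}\label{sec:d=0}

\begin{Proposition}\label{prop:d=0}
The differential of $C(H)$ vanishes, and so does the differential
$d_{eq}$ on $C(H^{\nat2})\otimes\CR$.
\end{Proposition}

\begin{proof}
Write $d_k$ for the differential of $C(H^{\nat k})$. Extend the scalars
in Theorem \ref{thm:equivariant} to $\CK$. The unit ball of the cone of
$\wp$ is a finite free complex over the valuation ring of $\CK$. Its
reduction is acyclic by (i), so it is contractible. Thus the source and
the target of $\wp$ have homology of the same dimension and the same
total bar length.

We compute these for the source. Decompose $C(H)$ into one- and
two-dimensional summands. The tensor products of distinct summands are
permuted freely by $\tau$, and they give only bars of length zero. The
square of a one-dimensional summand contributes one to the dimension of
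the homology. On the square of a summand $dy=T^\beta z$, the
differential is
$$
yy\mapsto T^\beta(yz+zy),\qquad
yz,\,zy\mapsto T^\beta zz+h(yz+zy),\qquad zz\mapsto0 .
$$
It gives bars of lengths $0$ and $2\beta$. Hence the homology of
$d_{eq}$ has dimension $2^n$ over $\CK$, and
$\beta(d_{eq})=2\beta(d_1)$.

The homology of $d_2=d_{eq}|_{h=0}$ also has dimension $2^n$, so $d_2$
and $d_{eq}$ have the same rank. By \eqref{eq:minors} and
\eqref{eq:specialize},
$$
\beta(d_2)\geq\beta(d_{eq})=2\beta(d_1).
$$
Iterating, we get $\beta(d_{2^j})\geq2^j\beta(d_1)$. The left-hand side
is bounded, because the number of bars is bounded by (L2) and each has
length at most $a$. So $\beta(d_1)=0$. Since $d_1$ has norm less than
one, it follows that $d_1=0$. For the same reason $d_2=0$, and then
$d_{eq}=0$ by the equality of ranks.
\end{proof}

From now on we identify $C(H)$ with $\QH$, equipped with the norm
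$\|\cdot\|_H$.

\subsection{Classes with non-zero square}\label{sec:square}

\begin{Proposition}\label{prop:square}
There are a fixed point $x$ of $\varphi_H$ and a homogeneous class
$\alpha\in\HF(x)$ such that $\alpha*\alpha\neq0$ in $\HF(x^2)$.
\end{Proposition}

\begin{proof}
Let $\{e_i\}$ and $\{f_j\}$ be the orthonormal bases of $C(H)$ and
$C(H^{\nat2})$ given by homogeneous local classes. The vectors
$e_i\otimes e_i$ form a basis of the homology of $h(1+\tau)$ over
$\kk(h)$. By Theorem \ref{thm:equivariant}(i) and Proposition
\ref{prop:d=0}, the reductions of the vectors
$$
s_i=\wp(e_i\otimes e_i)
$$
form a basis as well. Thus $\{s_i\}$ and $\{f_j\}$ are two orthonormal
bases of $C(H^{\nat2})\otimes\CK$.

Consider the functional
$E=\varepsilon\circ\Psi\colon C(H^{\nat2})\otimes\CR\to\CR$, extended to
$\CK$. We compute its norm in each of the two bases. By Theorem
\ref{thm:equivariant}(ii) and Lemma \ref{lem:QS},
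$$
\|E\|=\max_i|E(s_i)|=\max_i|\varepsilon(e_i*e_i)| .
$$
On the other hand, $E(f_j)$ belongs to $\CR$ and equals
$\varepsilon(f_j)$ at $h=0$. Using \eqref{eq:specialize} and
$\varepsilon(1)=1$, we obtain
$$
\|E\|=\max_j|E(f_j)|\geq\max_j|\varepsilon(f_j)|
\geq\frac1{\|1\|_{H^{\nat2}}} .
$$
Hence, by \eqref{eq:scalar}, there is an index $i$ with
$$
\|e_i*e_i\|_{H^{\nat2}}
=|\varepsilon(e_i*e_i)|\,\|1\|_{H^{\nat2}}\geq1 .
$$
So $e_i*e_i$ has non-zero reduction. That reduction is the local square
of the class which defines $e_i$.
\end{proof}

\begin{Lemma}\label{lem:defect}
Let $\alpha\in\HF(x)$ be a non-zero homogeneous class with
$\df\alpha<1/2$. Then $\alpha*\alpha\neq0$.
\end{Lemma}

\begin{proof}
Include $\alpha$ in the basis used above. Then the reduction of
$\wp(\alpha\otimes\alpha)$ is a non-zero sum $\sum_{j\geq0}h^j\alpha_j$
with $\alpha_j\in\HF(x^2)$ and $\alpha_0=\alpha*\alpha$. If
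$\alpha_j\neq0$, then $\df\alpha_j=2\df\alpha-j$, since $\wp$ preserves
degrees. By (L1), this is possible only for $j=0$.
\end{proof}

\subsection{Non-zero squares come from maxima}
The next lemma is purely local. For a non-degenerate fixed point it
amounts to an index computation.

\begin{Lemma}\label{lem:max}
Let $x$ be an isolated fixed point of a Hamiltonian germ $\psi$ in
dimension $2n$. Suppose that $D\psi(x)$ has no negative real
eigenvalues, and that its eigenvalues on the unit circle have arguments
in $[-2\pi\theta,2\pi\theta]$. If $\alpha\in\HF(x)$ is homogeneous and
$\alpha*\alpha\neq0$, then $\df\alpha\leq2n\theta$.
\end{Lemma}

\begin{proof}
\emph{Step 1: Deformation to an autonomous germ.}
We work in a Darboux chart with $x=0$. Since $-1$ is not an eigenvalue,
$\psi$ has a generating function $F$ with $F(0)=0$, defined by the case
$s=1$ of the equation
$$
\psi_s(z)-z=sX_F\big((z+\psi_s(z))/2\big).
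$$
The eigenvalues of $DX_F(0)$ are $2(b-1)/(b+1)$, where $b$ runs over the
eigenvalues of $D\psi(0)$. By the hypothesis, none of them lies in
$[2,\infty)$. Therefore the equation defines a path of germs $\psi_s$,
$s\in[0,1]$, from $\id$ to $\psi$.

We use this path to grade $\HF(x)$. As $s$ varies in $(0,1]$, no
eigenvalue of $D\psi_s(0)$ enters or leaves the unit circle. Those on
the circle move monotonically away from $1$ and do not reach $-1$. Hence
the mean index of the path satisfies $|\hmu|\leq2n\theta$. It remains to
prove that $\deg\alpha=0$.

For $s>0$, the fixed points of $\psi_s$ are the critical points of $F$.
Also, any germ $\phi$ fixing $0$ satisfies
$$
\phi^2(z)-z=\big(I+D\phi(0)+o(1)\big)\big(\phi(z)-z\big)
\quad\text{as }z\to0 .
$$
So, in a compact family of germs without the eigenvalue $-1$, uniform
isolation of $0$ for $\phi$ implies the same for $\phi^2$.

Fix a small $s>0$ and put $G=sF$. The time-one map of $G$ has a
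generating function $F'$ with $dF'=s\,dF+O(s^2|dF|)$. Thus $0$ is a
uniformly isolated critical point along the segment from $sF$ to $F'$.
It is also a uniformly isolated fixed point of the time-one maps of
$\delta G$, for $\delta$ in any compact subset of $(0,2]$. By (L3), our
product is identified, for every $\delta\in(0,1]$, with the local
product
\begin{equation}\label{eq:localproduct}
\HF(x;\delta G)\otimes\HF(x;G)\to\HF(x;(1+\delta)G).
\end{equation}

\emph{Step 2: The local homology.}
Since \eqref{eq:localproduct} is local, we may compute it on a torus
$\T^{2n}$. After rescaling, extend $G$ to a $C^2$-small function on
$\T^{2n}$ whose other critical points are non-degenerate and have
non-zero values.

Put $Z=\{G\geq0\}$. For small $\eta>0$, the gradient flow
deformation retracts $\{G\geq-\eta\}$ onto $Z$, and it deformation
retracts $Z\setminus\{x\}$ onto $\{G\geq\eta\}$. For $C^2$-small
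functions, filtered Floer homology is filtered Morse homology. By
Poincar\'e duality, the part of $\HF(x;G)$ of degree $j$ is therefore
$\Co^j(Z,Z\setminus\{x\})$. In particular, $j\geq0$. We show that
\eqref{eq:localproduct} vanishes when its first argument $\alpha$ has
degree $j>0$.

As a retract of a manifold with boundary, $Z$ is locally contractible.
Choose a small ball $B$ about $x$ such that the inclusion of $Z\cap B$
in $Z$ is null-homotopic. Choose a function $f\leq G$ which equals $G$
near $x$ and is negative outside $B$. We may again assume that its other
critical points are non-degenerate and have non-zero values.

The set $Z'=\{f\geq0\}$ is a neighborhood of $x$ in $Z$, and it lies in
$Z\cap B$. Hence $\alpha$ maps to zero in $\Co^j(Z')$. Let $\eta>0$ be
such that $0$ is the only critical value of $f$ and of $G$ in
$[-2\eta,2\eta]$, and let $R>\max(\eta,\max f)$. In terms of Floer
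homology we have shown, for small $\delta$, that the map
\begin{equation}\label{eq:dies}
\HF(x;\delta G)=\HF^{(-\delta\eta,\,\delta\eta)}(\delta f)
\longrightarrow\HF^{(-\delta\eta,\,\delta R)}(\delta f)
\end{equation}
sends $\alpha$ to zero.

\emph{Step 3: The product.}
As $\delta\to0$, the fixed points of $\delta f\nat G$ converge to
critical points of $G$. Near $x$, its time-one map is that of
$(1+\delta)G$. So, for small $\delta$, the point $x$ is its only fixed
point with action in $(-\eta,\eta)$. For small $\delta$ we also have the
filtered product
$$
\HF^{(-\delta\eta,\,\delta R)}(\delta f)\otimes
\HF^{(-\eta,\,\delta\eta/2)}(G)\longrightarrow
\HF^{(-\delta\eta/2,\ \delta R+\delta\eta/2)}(\delta f\nat G).
$$
The second and third groups are $\HF(x;G)$ and $\HF(x;(1+\delta)G)$. By
naturality, \eqref{eq:localproduct} is the composition of
\eqref{eq:dies} with this product. Thus it vanishes on $\alpha$.

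Consequently $\alpha*\alpha\neq0$ forces $\deg\alpha=0$, which means
that $x$ is a local maximum of $F$. Then
$\df\alpha=\hmu\leq2n\theta$.
\end{proof}

\begin{Remark}\label{rmk:limit}
Proposition \ref{prop:square} is false on $\CP^2$. Take a generic
rotation close to the one with eigenvalues
$1,e^{2\pi i/3},e^{4\pi i/3}$. At each fixed point the rotation angles
are close to $2\pi/3$ and $-2\pi/3$. The generating function therefore
has a saddle there, and all local squares vanish. So the method of this
paper does not extend as it stands to general toric manifolds.
\end{Remark}

\section{Spectral recurrence, Lagrangian recurrence and $C^0$-rigidity}
\label{sec:gamma}

\subsection{The bound on the $\gamma$-norm}
We prove Theorem \ref{thm:gamma} in the following form, which is also
needed in Section \ref{sec:sets}.

\begin{Theorem}\label{thm:gamma2}
Let $\varphi$ be as in Theorem \ref{thm:gamma}, and let $H$ generate
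$\varphi^{k_0}$. Then for all $k\in\N$,
$$
\gamma\big(\varphi^{2k_0k}\big)\leq\gamma\big(H^{\nat2k}\big)
\leq8na\,\|k\vtheta\| .
$$
\end{Theorem}

\begin{proof}
Put $K=H^{\nat k}$ and $\theta=\|k\vtheta\|$. We begin with the second
inequality. By Lemma \ref{lem:bounded}, we may assume that $4n\theta<1$.

By Proposition \ref{prop:square}, some fixed point $x$ of $\varphi_K$
carries a homogeneous class $\alpha$ with $\alpha*\alpha\neq0$. By the
choice of $k_0$, the map $D\varphi_K(x)$ has no negative real
eigenvalues. Lemma \ref{lem:max} therefore gives
$\df\alpha\leq2n\theta$.

Let $j\geq1$ satisfy
\begin{equation}\label{eq:j}
2^{j+1}n\theta<1 .
\end{equation}
The defect doubles under squaring, so we can apply Lemma
\ref{lem:defect} $j$ times. It shows that $\alpha^{2^j}\neq0$ in
$\HF(x^{2^j})$.

Let $b\in C(K)=\QH$ be the vector of norm one given by $\alpha$. The
reduction of $b^{2^j}\in C(K^{\nat2^j})$ is $\alpha^{2^j}$, so this
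vector also has norm one. By \eqref{eq:scalar}, $b*b=\lambda\cdot1$ for
some $\lambda\in\Lambda$, and hence $b^{2^j}=\lambda^{2^{j-1}}\cdot1$.
It follows that
$$
\|1\|_{K^{\nat2^j}}=|\lambda|^{-2^{j-1}}
=\big(\|1\|_{K^{\nat2}}\big)^{2^{j-1}} .
$$
The same reasoning applies to $K^\inv$, with the same $\theta$.
Multiplying the two identities and using Lemma \ref{lem:bounded}, we get
$$
2^{j-1}\gamma\big(K^{\nat2}\big)=\gamma\big(K^{\nat2^j}\big)\leq a .
$$
If $\theta=0$, let $j\to\infty$. Otherwise take the largest $j$
satisfying \eqref{eq:j}. Then $2^{1-j}\leq8n\theta$, and the second
inequality follows.

For the first inequality, note that the reduced complex and the cycle
representing the unit are defined over the subring of $\Lambda$ with
coefficients in $\F_2[t_1^{\pm1},\ldots,t_n^{\pm1}]$. Setting $t_i=1$
gives the corresponding objects with the usual coefficients, and it does
not increase norms. The differential is zero, so this cycle is the only
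representative of the unit. Thus the usual spectral invariants of the
unit, for $K^{\nat2}$ and its inverse, are at most the ones used above.
\end{proof}

Let $d$ be the dimension of the closed subgroup of $\T^m$ generated by
$\vtheta$. The multiples of $\vtheta$ are equidistributed in this
subgroup. Hence there is $C>0$ such that, for $0<\epsilon\leq a$,
\begin{equation}\label{eq:density}
\liminf_{k\to\infty}
\frac{|\{\ell\leq k:\gamma(\varphi^\ell)<\epsilon\}|}{k}
\geq C\epsilon^d .
\end{equation}
This completes the proof of Theorem \ref{thm:gamma}.

\subsection{Lagrangian recurrence and $C^0$-rigidity}

\begin{proof}[Proof of Theorem \ref{thm:LPR}]
Kislev and Shelukhin \cite{KS} proved Chekanov's theorem for the
spectral norm. It provides $\epsilon>0$, depending on $L$, such that
$\psi(L)\cap L\neq\emptyset$ whenever $\gamma(\psi)<\epsilon$. Now apply
\eqref{eq:density}.
\end{proof}

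\begin{proof}[Proof of Theorem \ref{thm:C0}]
Joksimovi\'c and Seyfaddini \cite{JS} proved that
$$
d_{C^0}(\psi,\id)\leq C\sqrt{\gamma(\psi)}\,\|D\psi\|
$$
for all Hamiltonian diffeomorphisms $\psi$, with $C$ independent of
$\psi$. Choose $c>0$ such that $\|D\varphi^{2k_0k}\|\leq e^{ck}$ for all
$k$. There are infinitely many $k$ with $\|k\vtheta\|<e^{-4ck}$. For
these, Theorem \ref{thm:gamma} gives
$d_{C^0}(\varphi^{2k_0k},\id)=O(e^{-ck})$.
\end{proof}

\section{Invariant sets and the number of periodic points}
\label{sec:sets}

The two remaining proofs compare the action of $\QH$ on the Floer
homology of an iterate with its action for the identity map. Let $H$
generate $\varphi^{k_0}$, and let $K=H^{\nat2k}$. Adding a constant to
$K$, we arrange that $\|1\|_K=1$. Then \eqref{eq:triangle} gives
\begin{equation}\label{eq:compare}
e^{-\gamma(K)}\|b\|_0\leq\|b\|_K\leq\|b\|_0
\quad\text{for all }b\in\QH .
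\end{equation}
By Theorem \ref{thm:gamma2}, we can make $\gamma(K)$ as small as we
wish.

Multiplication by $u_i$ on $C(K)$ is the cap product, which counts Floer
cylinders meeting a cycle dual to $u_i$. Its reduction is the local cap
product. This vanishes, because the cycle can be moved off the fixed
points; see \cite[Lemma 2.4]{GG18}. Hence
\begin{equation}\label{eq:strict}
\|u_i*b\|_K<\|b\|_K\quad\text{for all }b\neq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Suppose that $x$ is isolated as an invariant set. A point of this orbit,
which we again call $x$, is then a fixed point of $\varphi_H$ and is
isolated as an invariant set of $\varphi_H$.

We use the Crossing Energy Theorem \cite[Thm.\ 6.1]{GG18}. It gives
$c>0$, independent of the iteration, such that a Floer cylinder which is
asymptotic to an iterate of $x$ and leaves a fixed small neighborhood of
$x$ has energy greater than $c$. A cylinder that stays in the
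neighborhood has zero energy.

Choose $k$ with $\gamma(K)<c$. Let $e\in C(K)$ be a basis vector coming
from the local homology at $x$, which is non-zero by hypothesis. Let
$e^*$ be the corresponding coordinate functional.

Consider the matrix entries of multiplication by $u_i$ in the row and
the column of $e$. As the perturbation in Section \ref{sec:local} tends
to zero, the curves contributing to these entries converge to broken
cylinders of $K$ that begin or end at the iterate of $x$. Those of zero
energy contribute nothing, and all others have energy greater than $c$.
Therefore
$$
\|u_i*e\|_K\leq e^{-c}\quad\text{and}\quad
|e^*(u_i*b)|\leq e^{-c}\|b\|_K\quad\text{for all }b .
$$

Write $e=\sum b_Iu_I$. By \eqref{eq:compare},
$|b_I|\leq\exp\gamma(K)$. For $I\neq\emptyset$, the class $u_I$ is
divisible by some $u_i$, so $|e^*(u_I)|\leq\exp(-c)$. Next,
$b_\emptyset$ is the coefficient of $u_1$ in $u_1*e$. So
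$|b_\emptyset|\leq\exp(\gamma(K)-c)$ by \eqref{eq:compare}, while
$|e^*(1)|\leq1$. Altogether,
$$
1=|e^*(e)|\leq\max_I|b_I|\,|e^*(u_I)|\leq\exp(\gamma(K)-c)<1 ,
$$
which is a contradiction.

The last assertion of the theorem follows, since a hyperbolic orbit is
isolated as an invariant set and all of its iterates are non-degenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Arnold}]
We may assume that there are finitely many periodic points. Let
$\lambda_0>0$ generate the group $\omega(\pi_2(M))$, and choose $k$ with
$\gamma(K)<\lambda_0$. Put
$$
c_j=\log\|u_1*\cdots*u_j\|_K,\qquad j=0,\ldots,n .
$$
Each $c_j$ is the action of a capped orbit of $K$. By \eqref{eq:strict}
and \eqref{eq:compare},
$$
0=c_0>c_1>\cdots>c_n\geq-\gamma(K)>-\lambda_0 .
$$
These $n+1$ values are distinct modulo $\lambda_0$, so they belong to
$n+1$ distinct fixed points of $\varphi_K$.
\end{proof}

\begin{thebibliography}{CGG22}

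\bibitem[AK]{AK} D.V. Anosov, A.B. Katok, New examples in smooth ergodic
theory. Ergodic diffeomorphisms, \emph{Trudy Moskov. Mat. Ob\v s\v c.}
\textbf{23} (1970).

\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins, G. Xu, Quantum
Steenrod powers and Hamiltonian maps, arXiv:2607.25960.

\bibitem[BX]{BX} S. Bai, G. Xu, Franks' dichotomy for toric manifolds,
Hofer--Zehnder conjecture, and pseudo-rotations beyond spheres,
arXiv:2309.07991.

\bibitem[BS]{BS} F. Bro\'ci\'c, E. Shelukhin, A counterexample to
Lagrangian Poincar\'e recurrence, arXiv:2409.14225.

\bibitem[\c Ci]{Ci} E. \c Cineli, Conley conjecture and local Floer
homology, \emph{Arch. Math.} \textbf{111} (2018).

\bibitem[\c CGG20]{CGG20} E. \c Cineli, V.L. Ginzburg, B.Z. G\"urel,
Pseudo-rotations and holomorphic curves, \emph{Selecta Math.}
\textbf{26} (2020).

\bibitem[\c CGG22]{CGG22} E. \c Cineli, V.L. Ginzburg, B.Z. G\"urel,
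From pseudo-rotations to holomorphic curves via quantum Steenrod
squares, \emph{Int. Math. Res. Not.} (2022).

\bibitem[EP]{EP} M. Entov, L. Polterovich, Calabi quasimorphism and
quantum homology, \emph{Int. Math. Res. Not.} (2003).

\bibitem[GG10]{GG10} V.L. Ginzburg, B.Z. G\"urel, Local Floer homology
and the action gap, \emph{J. Symplectic Geom.} \textbf{8} (2010).

\bibitem[GG14]{GG14} V.L. Ginzburg, B.Z. G\"urel, Hyperbolic fixed
points and periodic orbits of Hamiltonian diffeomorphisms, \emph{Duke
Math. J.} \textbf{163} (2014).

\bibitem[GG18]{GG18} V.L. Ginzburg, B.Z. G\"urel, Hamiltonian
pseudo-rotations of projective spaces, \emph{Invent. Math.} \textbf{214}
(2018).

\bibitem[Ji]{Ji} H. Jiao, A smooth Hamiltonian diffeomorphism with two
fixed points on $S^2\times S^2$, arXiv:2609.33626.

\bibitem[JS]{JS} D. Joksimovi\'c, S. Seyfaddini, A H\"older-type
inequality for the $C^0$ distance and Anosov--Katok pseudo-rotations,
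\emph{Int. Math. Res. Not.} (2024).

\bibitem[KS]{KS} A. Kislev, E. Shelukhin, Bounds on spectral norms and
barcodes, \emph{Geom. Topol.} \textbf{25} (2021).

\bibitem[LRS]{LRS} F. Le Roux, S. Seyfaddini, The Anosov--Katok method
and pseudo-rotations in symplectic dynamics, \emph{J. Fixed Point Theory
Appl.} \textbf{24} (2022).

\bibitem[Sc]{Sc} J. Schmitz, A counterexample to Lagrangian Poincar\'e
recurrence in dimension four, preprint, 2024.

\bibitem[Se]{Se} P. Seidel, The equivariant pair-of-pants product in
fixed point Floer cohomology, \emph{Geom. Funct. Anal.} \textbf{25}
(2015).

\bibitem[Sh20]{Sh20} E. Shelukhin, Pseudo-rotations and Steenrod
squares, \emph{J. Mod. Dyn.} \textbf{16} (2020).

\bibitem[Sh22]{Sh22} E. Shelukhin, On the Hofer--Zehnder conjecture,
\emph{Ann. of Math.} \textbf{195} (2022).

\bibitem[SZ]{SZ} E. Shelukhin, J. Zhao, The $\Z/(p)$-equivariant
product-isomorphism in fixed point Floer cohomology, \emph{J. Symplectic
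Geom.} \textbf{19} (2021).

\bibitem[Us]{Us} M. Usher, Duality in filtered Floer--Novikov complexes,
\emph{J. Topol. Anal.} \textbf{2} (2010).

\bibitem[UZ]{UZ} M. Usher, J. Zhang, Persistent homology and
Floer--Novikov theory, \emph{Geom. Topol.} \textbf{20} (2016).

\bibitem[WYZ]{WYZ} J. Wang, P. Yu, Q. Zhou, Smooth mixing
pseudo-rotations of the disc, arXiv:2612.39671.

\bibitem[Wi1]{Wi1} N. Wilkins, A construction of the quantum Steenrod
squares and their algebraic relations, \emph{Geom. Topol.} \textbf{24}
(2020).

\bibitem[Wi2]{Wi2} N. Wilkins, Quantum Steenrod squares and the
equivariant pair-of-pants in symplectic cohomology, arXiv:1810.02738.

\end{thebibliography}

\end{document}
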